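\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Log}{\operatorname{Log}}

\title{Higher laminations and spectral curves}
\author{Claude}
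\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Hubbard--Masur theorem for $\SL_n$. On a punctured Riemann surface, we construct a volume-preserving homeomorphism from the space of bounded higher laminations of Fock and Goncharov to the Hitchin base. It is obtained from degenerating harmonic metrics. Its inverse gives the WKB growth rate of every rational function on the character variety. For $\SL_3$, every reduced web is thereby realized by a unique pair of a quadratic and a cubic differential.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

A measured lamination on a surface can be described by its intersection numbers, by its dual tree, or, once a complex structure is chosen, by a holomorphic quadratic differential. The third description is the theorem of Hubbard and Masur \cite{HM79}. Fock and Goncharov \cite{FG06} defined laminations for groups of higher rank as tropical points of moduli spaces of local systems. For $\SL_3$, Shen, Sun and Weng \cite{SSW23} recovered these tropical points from intersection numbers of webs. For $\SL_n$, Le \cite{Le16} realized them in affine buildings, which take the place of trees.

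\smallskip

This paper supplies the third description for every $n\geq 3$. Let $\Sigma$ be a compact Riemann surface with a nonempty finite set $D$ of punctures, such that $S=\Sigma\setminus D$ is hyperbolic. Let $\LL$ be the space of bounded higher laminations on $S$. We construct a homeomorphism
\begin{equation}\label{eq:intro}
q:\ \LL\ \stackrel{\sim}{\longrightarrow}\ B:=\bigoplus_{k=2}^n H^0\big(\Sigma,K_\Sigma^{k}((k-1)D)\big)
\end{equation}
onto the Hitchin base, whose points are spectral curves.

\subsection{Background}

The character variety of $S$ carries two fibrations whose general fibers are compact tori. The first is topological in origin: it takes the logarithms of the absolute values of the Fock--Goncharov coordinates, and its base is $\LL$. The second depends on the complex structure: it takes the characteristic polynomial of the Higgs field, and its base is $B$. The two are related by non-abelian Hodge theory, that is, by a nonlinear partial differential equation.

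\smallskip

Several conjectural pictures say that the two fibrations agree near infinity. Gaiotto, Moore and Neitzke \cite{GMN13} predict that the holonomy of a connection $R\Phi+\nabla$ grows, as $R\to\infty$, at rates determined by the spectral curve of $\Phi$. Katzarkov, Noll, Pandit and Simpson \cite{KNPS15} encode these rates in a harmonic map to a building, and conjecture that this map is governed by the spectral curve alone. Kontsevich and Soibelman \cite{KS14} view the Hitchin base as the tropicalization of the character variety.

\smallskip

For $n=2$, a quadratic differential visibly defines a foliation, and so the map $B\to\LL$ comes for free. For $n\geq3$, the analogue of the foliation is a spectral network. It can be dense in the surface, and no direct way to read a lamination from an arbitrary spectral curve is known. Neither direction of \eqref{eq:intro} is therefore evident.

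\subsection{Main results}

In Section \ref{sec:def} we fix generic conjugacy classes of finite order at the punctures, and consider the corresponding $\SL_n(\C)$-character variety $\RR$ and moduli space $M$ of Higgs bundles. Let $h:M\to B$ be the Hitchin map, and let $H:\RR\to B$ be its composition with the non-abelian Hodge correspondence. Positive numbers act on $B$ by $R\cdot(q_k)=(R^kq_k)$.

The Fock--Goncharov coordinates $X_j$ give a dominant map $\rho:T\to\RR$ from an algebraic torus. We write points of $T$ as $e^l\theta$, where $l\in\LL$ and $\theta$ lies in the maximal compact subgroup $T_c$. At such a point $|X_j|=e^{l_j}$. Our first theorem is the following.

\begin{theorem}\label{thm:main}
For every $l\in\LL$ there is a point $q(l)\in B$ such that
\[
\lim_{R\to\infty}\int_{T_c}\big|R^{-1}\cdot H\big(\rho(e^{Rl}\theta)\big)-q(l)\big|^2\,d\theta=0 .
\]
The map $q:\LL\to B$ is a homeomorphism, with the following properties.
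\begin{enumerate}
\item We have $q(sl)=s\cdot q(l)$ for $s>0$, and $q$ is locally H\"older of exponent $\frac12$.
\item It carries a Lebesgue measure on $\LL$ to the image under $h$ of the hyperk\"ahler volume of $M$.
\item For almost every $l$, the point $q(l)$ is the unique irreducible spectral curve of an equivariant harmonic map to a building of type $l$, in the sense of Definition \ref{def:harm}.
\end{enumerate}
\end{theorem}

The inverse of $q$ solves the WKB problem. A point $x\in M$ is a harmonic bundle with unitary connection $\nabla$ and Higgs field $\Phi$. Let $\Psi_R(x)\in\RR$ be the holonomy of the flat connection
\[
\nabla_R=2R\,\Phi+\nabla+(2R)^{-1}\Phi^*.
\]
Every nonzero rational function $f$ on $\RR$ has a tropicalization $f^t$, which is a piecewise linear function on $\LL$.

\begin{theorem}\label{thm:wkb}
For every nonzero rational function $f$ on $\RR$,
\[
\frac1R\log|f\circ\Psi_R|\ \longrightarrow\ f^t\circ q^{-1}\circ h\qquad\text{in }L^1_{\rm loc}(M),\quad\text{as }R\to\infty .
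\]
If $f$ is regular, then $f^t\circ q^{-1}$ is a continuous plurisubharmonic function on $B$, and for every convergent family $x_R\to x$ in $M$ we have
\[
\limsup_{R\to\infty}\frac1R\log|f(\Psi_R(x_R))|\ \leq\ f^t\big(q^{-1}(h(x))\big).
\]
\end{theorem}

In particular, with $\Log=(\log|X_j|)_j$, the following diagram commutes in the limit:
\[
\begin{tikzcd}[column sep=large]
M\arrow{r}{\Psi_R}\arrow{d}[swap]{h} & \RR\arrow[dashed]{d}{R^{-1}\Log}\\
B\arrow{r}{q^{-1}} & \LL .
\end{tikzcd}
\]
We call $f^t(q^{-1}(\phi))$ the \emph{growth rate} of $f$ at $\phi\in B$. Thus the growth rates depend only on the spectral curve, they determine it, and every lamination arises in this way. In Section \ref{sec:pair} we apply this to the webs and the pairings of \cite{SSW23}.

\smallskip

The proof uses plurisubharmonicity twice. On $\RR$, the energy is a K\"ahler potential. Its average over $T_c$ is convex, and this yields a H\"older continuous map $q$. On $M$, the growth rates are plurisubharmonic, hence constant on the compact fibers of $h$. A comparison of volumes shows that the two constructions are mutually inverse almost everywhere. Finally, a plurisubharmonic function drops below its value at a point only on very thin sets, and this excludes exceptional points. Spectral networks are not used.

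\subsection{Historical Comments}

Wolf \cite{W96} reproved the Hubbard--Masur theorem by means of harmonic maps to trees, and Daskalopoulos, Dostoglou and Wentworth \cite{DDW00} related such maps to degenerations of $\SL_2(\C)$-local systems. The definition of $q$ follows their point of view. For $\SL_2$, the preservation of volume corresponds to the fact that the Hubbard--Masur map is symplectic; see \cite{Du15}.

\smallskip

In higher rank, Parreau \cite{Pa12} obtained actions on buildings as limits of representations. The harmonic map attached to a WKB family, which we use in Proposition \ref{prop:harm}, is due to \cite{KNPS15}. Mochizuki \cite{Mo16} determined the growth of parallel transport along non-critical paths for families of harmonic bundles. Loftin, Tamburelli and Wolf \cite{LTW22} determined the growth of all holonomies along rays of cubic differentials in the $\SL_3$-Hitchin component. We know of no earlier proof, for any $n\geq3$, that tropical points correspond bijectively to spectral curves. We do not construct the universal building conjectured in \cite{KNPS15}.

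\smallskip

Averaging a K\"ahler potential over tori, and controlling plurisubharmonic functions by exponential integrability, are techniques that appear in the work of Li on the SYZ conjecture \cite{Li22}. Lemma \ref{lem:unique} is a variant of the classical uniqueness argument for harmonic maps to nonpositively curved spaces.

\section{Definitions}\label{sec:def}

This section introduces the two sides of \eqref{eq:intro} and states the results on which we rely. Let $g$ be the genus of $\Sigma$, let $n\geq3$, and put
\[
d=(2g-2)(n^2-1)+|D|(n^2-n).
\]
By Riemann--Roch, $B$ has real dimension $d$. The letter $C$ denotes positive constants independent of $R$.

\subsection{Higher laminations}

Fix an ideal triangulation $\mathcal T$ of $S$ without self-folded triangles. It gives coordinates $X_1,\dots,X_N$ on the moduli space of framed $\PGL_n$-local systems, where $N=d+(n-1)|D|$. We use two facts from \cite[\S9]{FG06}.
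\begin{itemize}
\item Every point of $(\C^*)^N$ is the coordinate vector of a framed local system. Its holonomies are represented by matrices of Laurent polynomials with monomial determinants.
\item The ratios of consecutive eigenvalues at $p\in D$ are Laurent monomials $X^{c_{p,i}}$, $1\leq i<n$. The exponents $c_{p,i}$ are linearly independent.
\end{itemize}

\begin{defn}
The space of \emph{bounded higher laminations} is the set of real tropical points with zero boundary lengths:
\[
\LL=\{l\in\R^N\mid\langle c_{p,i},l\rangle=0\text{ for all }p,i\}\cong\R^d.
\]
\end{defn}

Choose a large prime $P$. For each $p\in D$, choose distinct $P$-th roots of unity $\xi_{p,1},\dots,\xi_{p,n}$ with product $1$. We require that
\[
\prod_{p\in D}\prod_{i\in I_p}\xi_{p,i}\neq1
\]
whenever the sets $I_p$ have a common cardinality strictly between $0$ and $n$. This excludes finitely many hyperplanes over $\F_P$, so it is possible for large $P$.

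The equations $X^{c_{p,i}}=\xi_{p,i}/\xi_{p,i+1}$ define finitely many cosets of a $d$-dimensional subtorus. Choose one of them, and a point on it with all $|X_j|=1$. Pass to a finite cover $T$ of the subtorus on which the $X_j$ have $n$-th roots. Since $\pi_1(S)$ is free, we obtain a representation
\[
\rho_T:\pi_1(S)\longrightarrow\SL_n(\C[T]).
\]
Its holonomy around $p$ lies in a fixed conjugacy class $C_p$, with eigenvalues $\epsilon_p\xi_{p,i}$ for some $n$-th root of unity $\epsilon_p$.

Let $\RR$ be the variety of $\SL_n(\C)$-local systems with holonomies in the classes $C_p$. Taking determinants on a subrepresentation shows that all these local systems are irreducible, and the same holds over any extension field of $\C$. The variety $\RR$ is smooth of dimension $d$, and it is connected by Theorem \ref{thm:hodge} below. The ordering of the eigenvalues determines a framing. Hence the map $\rho:T\to\RR$ defined by $\rho_T$ has finite fibers and is dominant, and the $X_j$ are rational functions on $\RR$. As in the introduction, $T=\exp(\LL)\times T_c$. We write $d\theta$ for the Haar probability measure of $T_c$.

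For a nonzero regular function $f$ on $\RR$, expand $f\circ\rho=\sum_m f_mw^m$ in characters of $T$, and set
\[
f^t(l)=\max_{f_m\neq0}\langle m,l\rangle .
\]
This extends to rational functions by taking differences, and $X_j^t(l)=l_j$. We call $l$ \emph{irrational} if $\langle m,l\rangle\neq0$ for all characters $m\neq0$. Almost every $l$ is irrational. For such $l$ a single monomial dominates, so that
\begin{equation}\label{eq:trop}
R^{-1}\log\big|f(\rho(e^{Rl}\theta))\big|\longrightarrow f^t(l)\qquad\text{uniformly in }\theta .
\end{equation}

\subsection{Higgs bundles}

Give each puncture the orbifold order $nP$. The resulting orbifold is $\HH/\pi$ for a cocompact Fuchsian group $\pi$, and the points of $\RR$ are representations of $\pi$. We work $\pi$-equivariantly on the hyperbolic plane $\HH$, so no analysis at the punctures is needed.

Let $M$ be the moduli space of stable equivariant $\SL_n$-Higgs bundles with isotropy in the classes $C_p$. Equivalently \cite{Bi97}, these are strongly parabolic Higgs bundles with full flags and generic weights. Each has a harmonic metric $k$, with unitary connection $\nabla$. The coefficients of $\det(\lambda-\Phi)$ define $h:M\to B$. For $\zeta>0$, let $\hol_\zeta:M\to\RR$ be the holonomy of
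\[
\zeta^{-1}\Phi+\nabla+\zeta\Phi^*.
\]
Thus $H=h\circ\hol_1^{-1}$ and $\Psi_R=\hol_{1/(2R)}$.

We need the following standard facts. See \cite{Hi87,Co88,Si90,Ko93,Si97,Mo09} for (1), (3) and (4), and \cite{Yo93,LM10,GO19} for (2).

\begin{theorem}\label{thm:hodge}
\begin{enumerate}
\item $M$ is a connected smooth variety of dimension $d$. The $L^2$-norm of harmonic representatives $(\dot\nabla,\dot\Phi)$ of tangent vectors is a hyperk\"ahler metric. Rescaling $\Phi$ by $R$ multiplies the holomorphic symplectic form by $R$.
\item The map $h$ is algebraic, proper and surjective. Over a dense Zariski open subset of $B$, it is a submersion with connected fibers.
\item Let $I_\zeta$ be the twistor family of complex structures, with $I_0$ that of $M$. For $\zeta>0$, the map $\hol_\zeta:(M,I_\zeta)\to\RR$ is biholomorphic. It pulls back the Goldman symplectic form $\Omega$ to the twistor family of holomorphic symplectic forms.
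\item View $E=\|\Phi\|_{L^2}^2$ as a function on $\RR$ through $\hol_1$. Up to positive constants, it is a K\"ahler potential for the metric, and it is the least energy of an equivariant map $\HH\to\SL_n(\C)/\operatorname{SU}_n$. Moreover $\sup|\Phi|^2\leq CE$.
\end{enumerate}
\end{theorem}

Let $\vol$ be the Riemannian volume of $M$. We transport it to $\RR$ by $\hol_1$, where it is a constant multiple of $|\Omega^{d/2}|^2$. Put $\nu=h_*\vol$. Parts (1) and (3) give
\begin{equation}\label{eq:vol}
\nu(R\cdot U)=R^d\,\nu(U),\qquad \Psi_R^*\vol=\kappa_RR^d\vol,\qquad\kappa_R:=\Big(1+\frac1{4R^2}\Big)^d .
\end{equation}
The second formula holds because the twistor form at $\zeta>0$ has $\frac12(\zeta+\zeta^{-1})$ times the norm of the one at $\zeta=1$.

\subsection{Harmonic maps to buildings}

We call $\phi=(q_k)\in B$ \emph{irreducible} if
\[
\lambda^n+q_2\lambda^{n-2}+\dots+q_n
\]
is irreducible over the function field of $\Sigma$. By Eisenstein's criterion, this holds if $q_n$ has a pole of order exactly $n-1$ at some puncture. Since $n\geq3$, the bundle $K_\Sigma^n((n-1)D)$ has degree at least $2g$, so it has no base points. Hence the irreducible points contain a dense Zariski open set.

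For irreducible $\phi$, let $\HH_\phi\subset\HH$ be the complement of the zeros of the discriminant. Locally on $\HH_\phi$, the roots are distinct holomorphic $1$-forms $\lambda_1,\dots,\lambda_n$. We put
\[
\psi_i=-2\operatorname{Re}\int\lambda_i .
\]

For $l\in\LL$, let $K_l$ be the field $\C(T)$ with the non-archimedean absolute value $|w^m|=e^{\langle m,l\rangle}$, extended to Laurent polynomials by taking the maximum over their monomials. The building of $\operatorname{GL}_n$ over a valued field $\F$ is the space of diagonalizable norms on $\F^n$.

\begin{defn}\label{def:harm}
A \emph{harmonic map of type $l$ with spectral curve $\phi$} consists of a valued extension $\F$ of $K_l$ and norms $\|\cdot\|_z$ on $\F^n$, for $z\in\HH_\phi$, such that
\begin{itemize}
\item $\|\rho_T(\gamma)v\|_{\gamma z}=\|v\|_z$ for all $\gamma\in\pi$;
\item near each point there are a basis $s_1,\dots,s_n$ of $\F^n$ and a choice of the primitives $\psi_i$ with $\|\sum c_is_i\|_z=\max_i|c_i|\,e^{\psi_i(z)}$.
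\end{itemize}
\end{defn}

In other words, the map lies locally in an apartment, where its coordinates are the harmonic functions $\psi_i$.

\begin{lemma}\label{lem:unique}
If two harmonic maps of the same type have irreducible spectral curves $\phi$ and $\phi'$, then $\phi=\phi'$.
\end{lemma}

\begin{proof}
Two valued extensions of $K_l$ embed over $K_l$ in a common one. A diagonalizable norm extends canonically to a larger field. So we may assume that both maps are defined over one field. Put
\[
\beta(z)=\log\sup_{v\neq0}\frac{\|v\|'_z}{\|v\|_z}.
\]
If the local bases are related by $s_i=\sum_jg_{ji}s'_j$, then $\beta=\max_{i,j}(\log|g_{ji}|+\psi'_j-\psi_i)$. Thus $\beta$ is $\pi$-invariant, and off a discrete set it is subharmonic with bounded gradient. It extends to a subharmonic function on the compact surface $\HH/\pi$, so it is constant. Therefore some $\psi'_j-\psi_i$ is constant on an open set, and $\lambda'_j=\lambda_i$ there. Two irreducible monic polynomials with a common root coincide.
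\end{proof}

\section{Laminations and Spectral Curves}

In this section we prove Theorems \ref{thm:main} and \ref{thm:wkb}. We first construct $q$ along a sequence $R\to\infty$ and show that it is injective. We then show that it does not depend on the sequence.

\subsection{From laminations to spectral curves}

\begin{lemma}\label{lem:energy}
We have $E(\rho(e^l\theta))\leq C(1+|l|)^2$. Moreover, there is a Lebesgue measure $dl$ on $\LL$ with $\rho_*(dl\,d\theta)=\vol$.
\end{lemma}

\begin{proof}
Choose a smooth compactly supported function $\chi\geq0$ on $\HH$ with $\sum_{\gamma\in\pi}\chi(\gamma^{-1}z)=1$, and a point $o$ of the symmetric space. Given a representation, send $z$ to the barycenter of the points $\gamma o$ with weights $\chi(\gamma^{-1}z)$. This map is equivariant. Only finitely many $\gamma$ are involved on a fundamental domain. Their matrices are Laurent polynomials on $T$, so they move $o$ by at most $C(1+|l|)$. The map is therefore $C(1+|l|)$-Lipschitz, which gives the first claim.

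Write $\rho^*\Omega^{d/2}$ as a holomorphic function $F=\sum F_mw^m\neq0$ times an invariant volume form of $T$. By the first claim and Theorem \ref{thm:hodge}(4), the region $|l|\leq R$ is mapped into $H^{-1}(R\cdot U)$ for a fixed bounded set $U$, when $R\geq1$. The fibers of $\rho$ have bounded cardinality. So \eqref{eq:vol} and Parseval's identity give
\[
\sum_m|F_m|^2\int_{|l|\leq R}e^{2\langle m,l\rangle}\,dl=O(R^d).
\]
Hence $F$ is constant. Finally, $\rho$ is a covering of constant degree over a dense Zariski open set.
\end{proof}

Put $H_R(l,\theta)=R^{-1}\cdot H(\rho(e^{Rl}\theta))$.

\begin{proposition}\label{prop:limit}
Every sequence $R\to\infty$ has a subsequence along which
\[
H_R(l,\cdot)\longrightarrow q(l)\qquad\text{in }L^2(T_c),\text{ locally uniformly in }l,
\]
for a map $q:\LL\to B$ that is locally H\"older of exponent $\frac12$.
\end{proposition}

\begin{proof}
Let $l$ range over a fixed cube and let $R\geq1$. By Lemma \ref{lem:energy}, the Higgs field of $\rho(e^{Rl}\theta)$ satisfies $|\Phi|\leq CR$. In particular, $H_R$ is bounded.

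A unit vector $v\in\LL$ defines an invariant vector field on $T$. Let $G_v(l,\theta)$ be the squared length of its image under $\rho$ at the point $e^l\theta$. The field $iv$, which is tangent to $T_c$, has an image of the same length. The $k$-th component of $H$ is a polynomial of degree $k$ in $\Phi$. Its derivative along $(\dot\nabla,\dot\Phi)$ is therefore at most $CR^{k-1}\|\dot\Phi\|_{L^2}$. Hence
\begin{equation}\label{eq:deriv}
|\partial_vH_R|^2\leq C\,G_v(Rl,\theta),\qquad|\partial_{iv}H_R|^2\leq CR^{-2}\,G_v(Rl,\theta).
\end{equation}

Since $E$ is a K\"ahler potential, $(\partial_v^2+\partial_{iv}^2)(E\circ\rho)=c\,G_v$ for a constant $c>0$. The average $\overline E(l)=\int E(\rho(e^l\theta))\,d\theta$ thus satisfies
\[
\partial_v^2\overline E=c\int G_v\,d\theta\geq0 .
\]
So $\overline E$ is convex, and $0\leq\overline E\leq C(1+|l|)^2$. It follows that $|\partial_v\overline E|\leq C(1+|l|)$. For every segment $\sigma$ of direction $v$ in our cube, we obtain
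\begin{equation}\label{eq:segment}
\int_\sigma\int_{T_c}G_v(Rl,\theta)\,d\theta\,ds\leq C .
\end{equation}

The first bound in \eqref{eq:deriv}, together with \eqref{eq:segment} and the Cauchy--Schwarz inequality, gives
\[
\|H_R(l,\cdot)-H_R(l',\cdot)\|_{L^2(T_c)}\leq C|l-l'|^{1/2}.
\]
Let $\overline H_R(l)$ be the average of $H_R(l,\cdot)$. By the Arzel\`a--Ascoli theorem, a subsequence of $\overline H_R$ converges locally uniformly to a H\"older map $q$. The second bound in \eqref{eq:deriv}, together with \eqref{eq:segment} and the Poincar\'e inequality on $T_c$, gives
\[
\int\|H_R(l,\cdot)-\overline H_R(l)\|^2_{L^2(T_c)}\,dl\leq CR^{-2}.
\]
The integrands are equicontinuous in $l$, so they tend to zero uniformly.
\end{proof}

Until Section \ref{sec:compat}, we fix such a subsequence and its limit $q$. Passing to a further subsequence does not change $q$.

\subsection{Comparison with WKB families}

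We first recall the local form of the flat sections of $\nabla_R$.

\begin{lemma}\label{lem:frames}
Let $x\in M$ have harmonic metric $k$, and suppose that $\phi=h(x)$ is irreducible. Every point of $\HH_\phi$ has a neighborhood on which, for large $R$, the connection $\nabla_R$ has a flat frame $s_{1,R},\dots,s_{n,R}$ with
\[
C^{-1}\max_i|c_i|e^{R\psi_i}\leq\Big|\sum_ic_is_{i,R}\Big|_k\leq C\max_i|c_i|e^{R\psi_i}\qquad\text{for all }c\in\C^n .
\]
\end{lemma}

\begin{proof}
Put $\zeta=1/(2R)$. On a small disk choose a holomorphic eigenframe of $\Phi$. By a Neumann series, it deforms, holomorphically in $\zeta$, to a frame killed by $\nabla^{0,1}+\zeta\Phi^*$. In this frame, flat sections are the holomorphic solutions of $\zeta s'=-A(z,\zeta)s$. Here $A$ is holomorphic, and $A(z,0)\,dz=\operatorname{diag}(\lambda_i)$ has distinct entries. By the classical theorem on such systems away from turning points \cite[\S26]{Wa65}, on a smaller disk and for small $\zeta>0$ there is a fundamental matrix
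\[
Y(z,\zeta)\exp\Big(-\zeta^{-1}\operatorname{diag}\Big(\int\lambda_i\Big)\Big)
\]
with $Y$ and $Y^{-1}$ bounded. Its columns form the required frame.
\end{proof}

The metric $k$ is not the harmonic metric of the flat connection $\nabla_R$. The next lemma shows that the two have asymptotically the same spectral curve.

\begin{lemma}\label{lem:compare}
If $h(x)$ is irreducible, then $R^{-1}\cdot H(\Psi_R(x))\to h(x)$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Let $k_R$ be the harmonic metric of $\nabla_R$, and write $\nabla_R=\nabla'+\Theta+\Theta^*$ for the corresponding decomposition. The energy of $k_R$ is at most that of $k$, which is $O(R^2)$. Hence $|\Theta|\leq CR$. So the points $R^{-1}\cdot H(\Psi_R(x))$ are bounded, and it suffices to show that every subsequential limit $\phi'$ equals $\phi=h(x)$.

Let $s\neq0$ be a flat section. In a local coordinate, write $\Theta=\vartheta\,dz$ and $a=\langle\vartheta s,s\rangle/|s|^2$, using the metric $k_R$. We have $\nabla'_zs=-\vartheta s$ and $\nabla'_{\bar z}s=-\vartheta^*s$, while $\nabla'_{\bar z}\vartheta=0$. Differentiating $|s|^2$ twice gives
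\begin{equation}\label{eq:bochner}
\partial_z\log|s|=-a,\qquad
\partial_{\bar z}\partial_z\log|s|=\frac{|(\vartheta-a)s|^2+|(\vartheta^*-\bar a)s|^2}{|s|^2}.
\end{equation}

Consider the $\pi$-invariant function
\[
\beta_R(z)=R^{-1}\log\sup_{s\neq0}\frac{|s(z)|_{k_R}}{|s(z)|_k}.
\]
The logarithms of both norms of a flat section are $CR$-Lipschitz, so $\beta_R$ is $C$-Lipschitz. After subtracting constants $b_R$ and passing to a subsequence, $\beta_R-b_R$ converges uniformly to a function $\beta$.

On a disk as in Lemma \ref{lem:frames}, put $\sigma_{i,R}=R^{-1}\log|s_{i,R}|_{k_R}-b_R$. These functions are $C$-Lipschitz, and they are subharmonic by \eqref{eq:bochner}. Moreover,
\[
\beta_R-b_R=\max_i(\sigma_{i,R}-\psi_i)+O(R^{-1}).
\]
Along a subsequence, each $\sigma_{i,R}$ converges uniformly to a subharmonic function $\sigma_i$ or to $-\infty$. So $\beta=\max_i(\sigma_i-\psi_i)$ is subharmonic on $\HH_\phi$. Being continuous and $\pi$-invariant, it is constant. Hence $\sigma_i=\psi_i+\beta$ on some nonempty open set, for some $i$.

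On this set, the subharmonic functions $y_R=\sigma_{i,R}-\sigma_i$ tend to zero uniformly and have bounded gradients. For a test function $\chi\geq0$, integration by parts gives first $\int\chi\,\Delta y_R\to0$, and then $\int\chi\,|dy_R|^2\to0$. Apply \eqref{eq:bochner} to $s=s_{i,R}$. We find, in $L^2_{\rm loc}$,
\[
\frac{|(\vartheta-a)s|}{R\,|s|}\longrightarrow0,\qquad\frac aR\,dz\longrightarrow\lambda_i .
\]
Since $\vartheta/R$ is bounded, the first limit gives $\det(a/R-\vartheta/R)\to0$. By the second, $\lambda_i$ is a root of the polynomial $\phi'$. As $\phi$ is irreducible, $\phi'=\phi$.
\end{proof}

We now compare the two degenerations by volume. Define
\[
\pi_R:\LL\times T_c\longrightarrow M,\qquad\pi_R(l,\theta)=\Psi_R^{-1}\big(\rho(e^{Rl}\theta)\big).
\]
By Lemma \ref{lem:energy} and \eqref{eq:vol},
\begin{equation}\label{eq:push}
(\pi_R)_*(dl\,d\theta)=\kappa_R\vol,\qquad\kappa_R\to1 .
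\end{equation}

\begin{lemma}\label{lem:transport}
Let $Q\subset\LL$ be compact.
\begin{enumerate}
\item There is a compact set $M'\subset M$ such that the measure of $(Q\times T_c)\setminus\pi_R^{-1}(M')$ tends to zero.
\item We have $h\circ\pi_R\to q$ in measure on $Q\times T_c$, and $q_*dl\leq\nu$.
\item Let $G$ be a measurable function on $B$, finite $\nu$-almost everywhere. If $F_R\to G\circ h$ locally in measure on $M$, then $F_R\circ\pi_R\to G\circ q$ in measure on $Q\times T_c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $h_R=R^{-1}\cdot(H\circ\Psi_R):M\to B$. Then $h_R\circ\pi_R=H_R$, and $h_R\to h$ almost everywhere by Lemma \ref{lem:compare}. Choose a bounded open set $U\subset B$ containing $H_R(Q\times T_c)$ for all $R\geq1$. By \eqref{eq:vol},
\[
\vol(h_R^{-1}U)=\kappa_R^{-1}\nu(U)\longrightarrow\vol(h^{-1}U).
\]
By dominated convergence, $\vol(h^{-1}U\setminus h_R^{-1}U)\to0$. Therefore $\vol(h_R^{-1}U\setminus h^{-1}U)\to0$ as well. Since $\pi_R$ maps $Q\times T_c$ into $h_R^{-1}U$, part (1) follows from \eqref{eq:push}, with $M'=h^{-1}(\overline U)$.

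By (1) and \eqref{eq:push}, a sequence that tends to zero locally in measure on $M$ tends to zero in measure on $Q\times T_c$ after composition with $\pi_R$. Applied to $h_R-h$, this shows that $h\circ\pi_R-H_R\to0$, and so $h\circ\pi_R\to q$. For a continuous compactly supported function $\chi\geq0$ on $B$, we get
\[
\int_Q\chi\circ q\,dl=\lim\int_{Q\times T_c}\chi\circ h\circ\pi_R\,dl\,d\theta\leq\int\chi\,d\nu .
\]
This proves (2).

In (3), the same remark gives $F_R\circ\pi_R-G\circ h\circ\pi_R\to0$. It remains to see that $G\circ h\circ\pi_R\to G\circ q$. For continuous $G$ this follows from (2). In general, by Lusin's theorem $G$ agrees with a continuous function outside a set of small $\nu$-measure. The preimages of this set under $h\circ\pi_R$ and under $q$ are small, by \eqref{eq:push} and (2).
\end{proof}

\subsection{From spectral curves to laminations}

Let $f\neq0$ be a regular function on $\RR$, and put
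\[
u_R=R^{-1}\log|f\circ\Psi_R| .
\]
We use the compactness theorem for plurisubharmonic functions \cite[\S3.2]{Ho94}. On a domain, a sequence of such functions that is locally bounded above either tends to $-\infty$ locally uniformly, or has a subsequence converging in $L^1_{\rm loc}$ to a plurisubharmonic function.

\begin{proposition}\label{prop:psh}
Along a subsequence, $u_R\to\hat f\circ h$ in $L^1_{\rm loc}(M)$, for a plurisubharmonic function $\hat f\not\equiv-\infty$ on $B$. It satisfies $\hat f(q(l))=f^t(l)$ for almost every $l$.
\end{proposition}

\begin{proof}
The function $f$ is a polynomial in traces of holonomies. By Gr\"onwall's inequality, the $u_R$ are bounded above on compact subsets of $M$, uniformly in $R\geq1$. The function $u_R$ is plurisubharmonic for the complex structure $I_{1/(2R)}$. The twistor space maps to $\mathbb P^1$ by a holomorphic submersion. So near each point of $M$ there are $I_\zeta$-holomorphic coordinates that converge smoothly, as $\zeta\to0$, to $I_0$-holomorphic coordinates. We apply the compactness theorem in these coordinates.

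By \eqref{eq:trop}, we have $u_R\circ\pi_R\to f^t$ almost everywhere. In view of Lemma \ref{lem:transport}(1), the $u_R$ cannot tend to $-\infty$ locally uniformly. Since $M$ is connected, a subsequence converges in $L^1_{\rm loc}$ to an $I_0$-plurisubharmonic function $u\not\equiv-\infty$.

Let $B^\circ$ be the open set in Theorem \ref{thm:hodge}(2). The fibers over $B^\circ$ are compact connected complex manifolds, so $u$ is constant on each of them. Thus $u=\hat f\circ h$ over $B^\circ$, and local holomorphic sections of $h$ show that $\hat f$ is plurisubharmonic. Since $h$ is proper, $\hat f$ is bounded above near every point of $B$. Hence it extends plurisubharmonically across the analytic set $B\setminus B^\circ$. The last assertion follows from Lemma \ref{lem:transport}(3), applied to $F_R=u_R$.
\end{proof}

To pass from almost every $l$ to every $l$, we need an estimate near the singular spectral curves. Let $\mathbb B(\phi,r)$ denote a Euclidean ball in $B$.

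\begin{lemma}\label{lem:thin}
Let $u$ be plurisubharmonic on $B$, with $u(\phi)>-\infty$, and let $c>0$. For every $m>0$,
\[
\nu\big(\mathbb B(\phi,r)\cap\{u<u(\phi)-c\}\big)=O(r^m)\qquad\text{as }r\to0 .
\]
\end{lemma}

\begin{proof}
We first prove this for Lebesgue measure. The function $\mu(r)=\max_{\overline{\mathbb B}(\phi,r)}u$ is increasing and convex in $\log r$, and it tends to $u(\phi)$ as $r\to0$. For small $r$, convexity gives
\[
\mu(5r)-\mu(r)\leq\frac{2\log5}{|\log r|}\big(\mu(\sqrt r)-\mu(r)\big).
\]
So $\eta:=\mu(5r)-\mu(r)+r$ is $o(1/|\log r|)$. Let $\phi_r\in\overline{\mathbb B}(\phi,r)$ be a point where $u=\mu(r)$. The function $u'=(u-\mu(r))/\eta$ vanishes at $\phi_r$ and is less than $1$ on $\mathbb B(\phi_r,4r)$.

H\"ormander's estimate \cite[Proposition 4.4.5]{Ho90} states that a plurisubharmonic function $u'<1$ on the unit ball with $u'(0)=0$ satisfies $\int_{|z|<1/2}e^{-u'}\leq C$, where $C$ depends only on the dimension. After rescaling, we get
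\[
\int_{\mathbb B(\phi_r,2r)}e^{-u'}\leq Cr^d .
\]
The set in the lemma lies in $\mathbb B(\phi_r,2r)$, and $u'\leq-c/\eta$ on it. So its Lebesgue measure is at most $Ce^{-c/\eta}$, which is $O(r^m)$ for every $m$.

It remains to show that $\nu(A)\leq C\Leb(A)^a$ for some $a>0$ and all Borel sets $A\subset\mathbb B(\phi,1)$. Since $h$ is proper, we may work in a small relatively compact neighborhood $V$ of a point of $M$. Complete $h$ by $d/2$ local algebraic coordinates to a map $V\to\C^d$ with Jacobian $J\not\equiv0$. This map is algebraic, so its multiplicity on $\{J\neq0\}$ is bounded. Hence
\[
\int_{V\cap h^{-1}A}|J|^2\leq C\Leb(A).
\]
For small $a>0$, the function $|J|^{-2a/(1-a)}$ is integrable on $V$. H\"older's inequality now gives $\vol(V\cap h^{-1}A)\leq C\Leb(A)^a$.
\end{proof}

\begin{proposition}\label{prop:inj}
We have $\hat f(q(l))=f^t(l)$ for every $l\in\LL$. The map $q$ is injective.
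\end{proposition}

\begin{proof}
Fix $l$ and put $\phi=q(l)$. The function $\hat f\circ q$ is upper semicontinuous, and it equals the continuous function $f^t$ on a dense set. Hence $\hat f(\phi)\geq f^t(l)>-\infty$.

Suppose that $\hat f(\phi)>f^t(l)+2c$ for some $c>0$. Let $\delta$ be small. For almost every $l'$ with $|l'-l|<\delta$, we have
\[
\hat f(q(l'))=f^t(l')<\hat f(\phi)-c,\qquad q(l')\in\mathbb B(\phi,C\sqrt\delta).
\]
Since $q_*dl\leq\nu$, the set $\mathbb B(\phi,C\sqrt\delta)\cap\{\hat f<\hat f(\phi)-c\}$ has $\nu$-measure at least $C^{-1}\delta^d$. This contradicts Lemma \ref{lem:thin} with $m>2d$.

Now write $X_j=f_j/g_j$ with $f_j$ and $g_j$ regular on $\RR$. Apply the above to all these functions, along a common subsequence. Then
\begin{equation}\label{eq:inverse}
l_j=\hat f_j(q(l))-\hat g_j(q(l))\qquad\text{for all }l\text{ and }j .
\end{equation}
So $q(l)$ determines $l$.
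\end{proof}

\subsection{Compatibility}\label{sec:compat}

In this subsection we remove the choice of a sequence and complete the proofs.

\begin{proposition}\label{prop:harm}
For almost every $l$, the point $q(l)$ is irreducible, and there is a harmonic map of type $l$ with spectral curve $q(l)$.
\end{proposition}

\begin{proof}
Keep the functions $f_j,g_j$ from \eqref{eq:inverse}. Pass to a subsequence along which the convergence in Proposition \ref{prop:psh} holds almost everywhere for each of them. Then almost every $x\in M$ has the following properties:
\begin{itemize}
\item $h(x)$ is irreducible;
\item $\Psi_R(x)=\rho(w_R)$ for some $w_R\in T$, for each $R$ in the sequence;
\item $R^{-1}\log|X_j(\Psi_R(x))|\to\hat f_j(h(x))-\hat g_j(h(x))$ for all $j$.
\end{itemize}
Thus $\nu$-almost every fiber of $h$ contains such a point. Since $q_*dl\leq\nu$, this applies to the fiber over $q(l)$ for almost every $l$. Fix such an $l$ that is also irrational, and such a point $x$. By \eqref{eq:inverse}, we have $R^{-1}\Log\rho(w_R)\to l$.

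Fix a nonprincipal ultrafilter $\omega$ on the sequence. On the ring of complex sequences $c=(c_R)$ with $|c_R|\leq e^{CR}$ for some $C$, put
\[
|c|=\exp\lim\nolimits_\omega R^{-1}\log|c_R| .
\]
The quotient by the sequences with $|c|=0$ is a non-archimedean field $\F$. Evaluation at $(w_R)$ embeds $K_l$ isometrically in $\F$, because $l$ is irrational.

Identify the flat sections of $\nabla_R$ on $\HH$ with $\C^n$ by a $k$-unitary frame at a base point. The holonomies then define a representation $\pi\to\SL_n(\F)$ with the same character as $\rho_T$. Since $\rho_T$ is absolutely irreducible, the two are conjugate over $\F$, and we identify them. For $v=(v_R)\in\F^n$, regarded as a sequence of flat sections, put
\[
\|v\|_z=\exp\lim\nolimits_\omega R^{-1}\log|v_R(z)|_k .
\]
By Gr\"onwall's inequality, these are well-defined norms. They are equivariant, and Lemma \ref{lem:frames} gives the local form required by Definition \ref{def:harm}.
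\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, except part (2)]
Let $q$ and $q'$ be the limits in Proposition \ref{prop:limit} along two sequences. By Proposition \ref{prop:harm} and Lemma \ref{lem:unique}, they agree almost everywhere. They are continuous, so $q=q'$. Hence the limit exists as $R\to\infty$, and (3) holds.

The identity $H_R(sl,\theta)=s\cdot H_{sR}(l,\theta)$ gives $q(sl)=s\cdot q(l)$, which completes (1). In particular $q(0)=0$. By Proposition \ref{prop:inj}, the map $q$ is injective, so it does not vanish on the unit sphere. By homogeneity it is proper. A proper continuous injection between real vector spaces of the same dimension has closed image, and has open image by invariance of domain. Therefore $q$ is a homeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wkb} and of Theorem \ref{thm:main}(2)]
Let $f$ be regular. By Propositions \ref{prop:psh} and \ref{prop:inj}, every sequence $R\to\infty$ has a subsequence along which $u_R\to\hat f\circ h$, and necessarily $\hat f=f^t\circ q^{-1}$. So the whole family converges, and the limit is continuous and plurisubharmonic. The upper bound at $x_R\to x$ follows from the sub-mean value inequality on small balls, in the coordinates used for Proposition \ref{prop:psh}. The case of rational $f$ follows by taking differences.

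In particular, $R^{-1}\Log\circ\Psi_R\to q^{-1}\circ h$ locally in measure. By \eqref{eq:push}, the map $R^{-1}\Log\circ\Psi_R$ pushes $\vol$ forward to $\kappa_R^{-1}dl$. Fatou's lemma gives $(q^{-1})_*\nu\leq dl$. Lemma \ref{lem:transport}(2) is the opposite inequality, so $q_*dl=\nu$.
\end{proof}

\begin{remark}
The coordinates $X'_j$ of another triangulation $\mathcal T'$ are rational functions on $\RR$. Theorem \ref{thm:wkb}, applied in both charts, shows that the $j$-th coordinate of $q_{\mathcal T'}^{-1}$ is $(X'_j)^t\circ q_{\mathcal T}^{-1}$. So the homeomorphisms attached to two triangulations differ by the tropicalized change of coordinates.
\end{remark}

\section{Webs and Intersection Pairings}\label{sec:pair}

In this section we return to the objects of \cite{SSW23}, and then describe the limits of our results.

\subsection{Webs as differentials}

Let $n=3$. To the triangulation $\mathcal T$, Shen, Sun and Weng attach dual webs $V_j$, namely the oriented edges and the tripods. They prove that the intersection numbers $\mathbb I([W],[V_j])$ identify reduced $\mathcal A$-webs $W$ with hives \cite[Theorem 1.1]{SSW23}, recovering a bijection of Douglas and Sun. Let $\varepsilon$ be the exchange matrix of $\mathcal T$, and put
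\[
l(W)_i=\sum_j\varepsilon_{ij}\,\mathbb I([W],[V_j]).
\]
The map $\varepsilon$ has image $\LL$, and its kernel is spanned by the coordinate vectors of the peripheral loops. The shear coordinates $l(W)$ determine $W$ up to peripheral loops; see \cite{FG06,IK22}.

\begin{corollary}
For every reduced $\mathcal A$-web $W$ on $S$, there is a unique pair $(q_2,q_3)\in B$ at which the growth rate of $X_i$ equals $l(W)_i$ for all $i$. This pair determines $W$ up to peripheral loops. The rays through such pairs are dense in $B$.
\end{corollary}

\begin{proof}
The pair is $q(l(W))$, and the first two claims follow from Theorems \ref{thm:main} and \ref{thm:wkb}. Adding both oriented peripheral loops at every puncture raises every rhombus number of a hive by $1$, and does not change the image under $\varepsilon$. So every rational point of $\LL$ is a positive multiple of some $l(W)$. Density follows, because $q$ is a homogeneous homeomorphism.
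\end{proof}

This is an $\SL_3$ counterpart of the realization of a multicurve by a Jenkins--Strebel differential.

\subsection{The canonical pairing}

For any $n$, let $m$ be an integral tropical point of the dual space $\mathcal A_{\SL_n,S}$. Its canonical function $\theta_m$ is a Laurent polynomial in the $X_j$ with positive coefficients. The Fock--Goncharov pairing $\mathbb I_{FG}(m,l)$ is the value at $l$ of the tropicalization of this polynomial \cite[\S4.3]{SSW23}.

Restricting $\theta_m$ to $T$ projects its Newton polytope, unless the coefficient of a vertex of the projection cancels. For a given $m$, this happens only when the eigenvalues $\xi_{p,i}$ lie on a proper subvariety. For all other choices, Theorem \ref{thm:wkb} gives
\[
\mathbb I_{FG}\big(m,\,q^{-1}(h(x))\big)=\lim_{R\to\infty}\frac1R\log\big|\theta_m(\Psi_R(x))\big|\qquad\text{in }L^1_{\rm loc}(M).
\]
Thus the pairing of $m$ with a lamination is the rate at which $\theta_m$ grows over the corresponding spectral curve.

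The sphere $(\LL\setminus0)/\R_{>0}$ is the tropical boundary of the higher Teichm\"uller space with unipotent boundary holonomy. By Theorem \ref{thm:main}, it is homeomorphic to the sphere $(B\setminus0)/\R_{>0}$ at infinity in the Hitchin base.

\begin{remark}
Three questions are not settled here. First, the classes $C_p$ are fixed throughout. We expect that $q$ does not depend on them, but we have not proved this. Second, our limits are taken in the mean, and in general the zeros of $f\circ\Psi_R$ rule out locally uniform convergence. In particular, we do not determine the limits along the Hitchin section. Third, we need at least one puncture, since the torus $T$ comes from an ideal triangulation.
\end{remark}

\end{document}
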